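# Langlands duality fails for the Donaldson–Thomas cohomology of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Safronov conjectured that the vanishing cycle cohomology of the stack of $G$-local systems on a closed oriented 3-manifold is invariant under Langlands duality. We disprove this for $(\mathrm{SL}_2,\mathrm{PGL}_2)$, on infinitely many graph manifolds and infinitely many hyperbolic manifolds, and for $(\mathrm{Sp}_{2r},\mathrm{SO}_{2r+1})$ in every rank. The BPS form of the conjecture fails too. We also disprove the Gunningham–Safronov conjecture identifying the generic skein module with degree zero vanishing cycle cohomology, even for an integral homology sphere.

## 1. Introduction

Let $M$ be a closed connected oriented 3-manifold and $G$ a connected complex reductive group. The stack $\mathrm{Loc}_G(M)$ has classical truncation $[\mathrm{Hom}(\pi_1M,G)/G]$ and carries a canonical perverse sheaf of vanishing cycles $\varphi$ [BBBJ, NS]. Let $p$ be the map to its good moduli space. Put
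$$H^*_G(M)=H^*(\mathrm{Loc}_G(M),\varphi),\qquad \mathrm{BPS}_G(M)=H^*\bigl({}^{p}\mathcal H^{\dim Z(G)}(p_*\varphi)\bigr).$$

**Conjecture 1** (Safronov; [HK, Conj. 1.8], [Ka, Conj. 1]). There is an isomorphism of graded vector spaces $H^*_G(M)\cong H^*_{G^\vee}(M)$.

Its BPS form asserts $\mathrm{BPS}_G(M)\cong\mathrm{BPS}_{G^\vee}(M)$; see [BDIKP, Conj. 10.3.33] and the 2026 survey [Da, Conj. 6.2].

The scheme $\mathrm{Hom}(\pi_1M,\mathrm{SL}_2)$ also carries a sheaf of vanishing cycles. Its cohomology is the Floer homology $HP^*_\sharp(M)$ of Abouzaid and Manolescu [AM]. Let $\mathrm{Sk}(M)$ be the Kauffman bracket skein module over $\mathbb C(t)$. The conjecture in the introduction of [GS], which goes back to [GJS], says the following for $G=\mathrm{SL}_2$.

**Conjecture 2** (Gunningham–Safronov). $\dim\mathrm{Sk}(M)=\dim HP^0_\sharp(M)$.

### Previous results

Kaubrys [Ka] proved Conjecture 1 for the 3-torus and $(\mathrm{SL}_p,\mathrm{PGL}_p)$ with $p$ prime. Hennecart and Kinjo [HK], extending [BDIKP], reduced it to an equivariant version of its BPS form. The related equality of numbers of flat bundles on $S^3/\Gamma$, for $\Gamma\subset \mathrm{SU}(2)$, was conjectured and partly proved by Kojima and Tachikawa [KT]. Jin and Wang [JW] treat that equality for all reductive groups.

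Gunningham and Safronov [GS] proved a local analytic counterpart of Conjecture 2. Detcherry, Kalfagianni and Sikora [DKS] proved that $\dim\mathrm{Sk}(M)$ is the number of $\mathrm{SL}_2$-characters when the character scheme is reduced and the skein module over $\mathbb Q[t^{\pm1}]$ is tame.

I know of no earlier counterexample to either conjecture.

### New results

**Theorem A.** For every $n\ge1$ there is a closed oriented graph manifold $M_n$ with $H_1(M_n)=\mathbb Z/(16n+4)$ and the following properties.

1. $\mathrm{BPS}_{\mathrm{SL}_2}(M_n)=H^{\rm even}_{\mathrm{SL}_2}(M_n)=0$, whereas $\mathrm{BPS}_{\mathrm{PGL}_2}(M_n)=H^{\rm even}_{\mathrm{PGL}_2}(M_n)$ has dimension $n$. This holds for every choice of orientation data defining $\varphi$.
2. For every $r\ge1$, the graded spaces $H^*_{\mathrm{Sp}_{2r}}(M_n)$ and $H^*_{\mathrm{SO}_{2r+1}}(M_n)$ are not isomorphic, even after a shift of degree.

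**Theorem B.** For every $n\ge2$ there is a closed hyperbolic manifold $N_n$, obtained by surgery on a twist knot, with
$$\dim H^0_{\mathrm{SL}_2}(N_n)=4n(n-1),\qquad \dim H^0_{\mathrm{PGL}_2}(N_n)\le 4n(n-1)-1 .$$
The same holds for the BPS cohomologies.

Thus neither inequality between the two sides of Conjecture 1 holds in general.

**Theorem C.** For every $l\ge0$ there is a closed graph manifold $Y_l$ with $|H_1(Y_l)|=d_l:=|6l-35|$ whose $\mathrm{SL}_2$-character scheme consists of $c_l=(d_l+1)/2+3l$ reduced points, and
$$\dim HP^0_\sharp(Y_l)\le c_l,\qquad \dim\mathrm{Sk}(Y_l)=c_l+1 .$$
In particular, Conjecture 2 fails for the integral homology sphere $Y_6$.

### Method and scope

A related lifting obstruction appears in Draper, Elduque and Kochetov [DEK, §§2–3]. They compute obstructions to grading a module by lifting commuting elements of an adjoint group to the simply connected cover. For semisimple elements, the commutator of the lifts is trivial exactly when the pair lies in a torus.

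A similar commutator arises from a Klein bottle relation in Theorem A. In Theorem B we sort representations by the value of a surgery relator on their lifts. Theorem C uses a gluing like that of Theorem A, together with a computation in the quantum torus.

The conjecture that *skein modules* are invariant under Langlands duality [Jor] is a different statement. Pei [Pe] gives physical arguments against it, and we do not settle it here.

## 2. Preliminaries

We use three standard properties of $\varphi$; see [BBDJS, BBBJ, Joy, NS].

**(V1)** On a smooth component of dimension $k$ of the classical scheme or stack, $\varphi=\mathcal L[k]$ for a rank one local system $\mathcal L$.

**(V2)** At a point with étale chart $\operatorname{Spec}\mathbb C[x]/(x^k)$, the stalk of $\varphi$ lies in degree $0$ and has dimension $k$. Indeed, the local model is the critical locus of $x^{k+1}$.

**(V3)** The canonical orientation is constructed from the adjoint local system. Hence the centre of $\mathrm{SL}_2$ acts trivially on the stalks of $\varphi$.

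Properties (V1) and (V2) hold for all orientation data. We use (V3) only for Theorem B.

Call $\rho:\pi\to G$ *rigid* if $H^1(\pi,\mathrm{Ad}\,\rho)=0$. Its orbit is then a smooth open subscheme of $\mathrm{Hom}(\pi,G)$. If the orbit is also closed, it gives a component $BZ$ of the stack, where $Z$ is the reductive centralizer of $\rho$. By (V1), this component contributes
$$H^*(BZ,\mathcal L)[-\dim Z],\quad\text{which lies in degrees }\dim Z+2j,\ j\ge0. \tag{1}$$
If $Z$ is connected, then $\mathcal L$ is trivial.

A representation in $\mathrm{SL}_2$ or $\mathrm{PGL}_2$ is *reducible* if it fixes a point of $\mathbb P^1$.

**Lemma 2.1.**

(a) Suppose $H^1(\pi,\mathbb C_\psi)=0$ for every character $\psi:\pi\to\mathbb C^\times$. Then every reducible representation in $\mathrm{SL}_2$ or $\mathrm{PGL}_2$ is diagonalizable and rigid, and its centralizer has dimension $1$ or $3$.

(b) Let $V$ be a $\pi$-module and $\Gamma\subset\pi$ a subgroup with $V^\Gamma=0$. Let $h$ be central in $\Gamma$ and act trivially on $V$. Then every cocycle $z:\pi\to V$ factors through $\pi/\langle\!\langle h\rangle\!\rangle$.

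*Proof.* (a) A triangular representation is an extension of two characters, and this extension splits by hypothesis. Its adjoint representation is then $\mathbb C\oplus\mathbb C_\psi\oplus\mathbb C_{\psi^{-1}}$.

(b) For $g\in\Gamma$, the equality $z(gh)=z(hg)$ gives $(g-1)z(h)=0$. So $z(h)=0$. Since $h$ acts trivially, $z$ vanishes on its normal closure. ∎

We also use the exterior $E_n$ of the $(2,2n+1)$ torus knot. Its group is
$$\pi_1E_n=\langle u,v\mid u^2=v^{2n+1}\rangle .$$
The central element $h=u^2$ and the meridian $\mu=uv^{-n}$ form a basis of the peripheral subgroup. The meridian normally generates the group, and $h=(4n+2)\mu$ in homology.

Every $\mathrm{PGL}_2$-representation of a knot group lifts to $\mathrm{SL}_2$, since the second cohomology with $\mathbb Z/2$ coefficients vanishes. Noncentral elements of $\mathrm{SL}_2$ have abelian centralizers. Therefore
$$\text{every nonabelian }\rho:\pi_1E_n\to\mathrm{SL}_2\text{ has }\rho(h)=\pm I. \tag{2}$$

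## 3. Proof of Theorem A

Let $K$ be the orientable interval bundle over the Klein bottle. Its group is $\langle a,b\mid bab^{-1}a=1\rangle$, with peripheral basis $a,b^2$. Define $M_n=E_n\cup K$ by the gluing
$$b^2=\mu,\qquad a=h\mu^{-1},$$
and put $\pi=\pi_1M_n$. In homology $\mu=2b$, $a=(4n+1)\mu$ and $2a=0$. Hence $H_1(M_n)=\mathbb Z/(16n+4)$.

**Proposition 3.1.** Every representation $\pi\to\mathrm{PGL}_2$ is rigid. There are exactly $n$ irreducible ones up to conjugacy. Each of these has trivial centralizer, and none lifts to $\mathrm{SL}_2$.

*Proof.* **Classification.** If $\rho(\pi_1E_n)$ is abelian, it is generated by $\rho(\mu)=\rho(b)^2$. Then $\rho(\pi)$ is cyclic, generated by $\rho(b)$.

Otherwise $\rho(h)=1$ by (2). Modulo $h$ we have $a=b^{-2}$, so the Klein bottle relation becomes $b^4=1$. Also $u=b^2v^n$, and $u^2=1$ says that $b^2$ inverts $v^n$, which generates $\langle v\rangle$. Thus $\rho$ factors through
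$$\Delta=\pi/\langle\!\langle h\rangle\!\rangle=\langle v,b\mid v^{2n+1}=b^4=1,\ b^2vb^{-2}=v^{-1}\rangle ,$$
and $\rho(v)\ne1$. After conjugation,
$$\rho(v):x\mapsto\zeta x,\qquad \rho(b^2):x\mapsto 1/x,\qquad \zeta^{2n+1}=1,\ \zeta\neq1,$$
with $\zeta$ determined up to inversion. These two maps have no common fixed point, and their centralizer is $\{x\mapsto\pm x\}$.

The involution $x\mapsto1/x$ has exactly two square roots, $x\mapsto(x\pm i)/(\pm ix+1)$. Conjugation by $x\mapsto-x$ exchanges them. So each of the $n$ pairs $\{\zeta,\zeta^{-1}\}$ gives exactly one conjugacy class, which is irreducible and has trivial centralizer.

**The lifting obstruction.** For such a representation, choose any lifts $\tilde a,\tilde b\in\mathrm{SL}_2$ of $\rho(a),\rho(b)$. The elements $\rho(a)=\rho(b)^{-2}$ and $\rho(b)$ lie in a torus, so $[\tilde b,\tilde a]=I$. Since $\rho(a)$ is an involution, $\tilde a^2=-I$. Therefore
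$$\tilde b\tilde a\tilde b^{-1}\tilde a=[\tilde b,\tilde a]\,\tilde a^2=-I,$$
and $\rho$ does not lift.

**Rigidity.** Let $\rho$ be irreducible and let $z$ be a cocycle with values in $\mathfrak{sl}_2$. By Lemma 2.1(b), applied to $\Gamma=\pi_1E_n$, it factors through $\Delta$. After subtracting a coboundary, $z$ vanishes on the finite group $\langle v,b^2\rangle$. On the finite group $\langle b\rangle$ it has the form $z(g)=g\nu-\nu$, and $b^2$ fixes $\nu$. But $b$ acts with eigenvalues $1,i,-i$, so $b$ and $b^2$ have the same fixed line. Hence $z=0$.

For reducible representations we check the hypothesis of Lemma 2.1(a). It holds for $\psi=1$ because $H_1(M_n)$ is finite. For $\psi\ne1$, a nonzero class $[z]$ would give a nonabelian reducible representation $g\mapsto(x\mapsto\psi(g)x+z(g))$. The classification excludes this. ∎

**Proof of A(1).** By Proposition 3.1, all representations in either group are rigid. So both stacks are finite disjoint unions of classifying stacks. By (1), reducible representations contribute only in positive odd degrees, and contribute nothing to BPS cohomology. For $\mathrm{SL}_2$ there are no other components. For $\mathrm{PGL}_2$ there are $n$ more, each a reduced point without automorphisms. Each of these contributes one dimension in degree $0$. ∎

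**Proof of A(2).** We use the decomposition theorem [HK, Thm. 1.7]. The spaces $\mathrm{BPS}_L(M)$ are finite-dimensional, they carry actions of the relative Weyl groups $W_G(L)$, and
$$H_G^*(M)\cong\bigoplus_{L}\Bigl(\mathrm{BPS}_L(M)\otimes H^*(BZ(L))[-\dim Z(L)]\Bigr)^{W_G(L)} . \tag{3}$$
Here $L$ runs over the conjugacy classes of Levi subgroups.

For $G=\mathrm{Sp}_{2r}$ or $\mathrm{SO}_{2r+1}$, set
$$\kappa(G)=\lim_{x\uparrow1}\,(1-x^2)^{r-1}\sum_{j\equiv r-1\ (2)}\dim H^j_G(M_n)\,x^j .$$
Levi subgroups with $\dim Z(L)\le r-2$ contribute zero to this limit. For the maximal torus $T$, the stack $\mathrm{Loc}_T(M_n)$ is a finite union of copies of $BT$. Its summand in (3) lies in degrees congruent to $r$ modulo $2$, so it also contributes zero.

The remaining Levi subgroups have semisimple rank one. They are

- $\mathrm{GL}_2\times\mathbb G_m^{r-2}$ in both groups, if $r\ge2$;
- $\mathrm{SL}_2\times\mathbb G_m^{r-1}$ in $\mathrm{Sp}_{2r}$;
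- $\mathrm{PGL}_2\times\mathbb G_m^{r-1}$ in $\mathrm{SO}_{2r+1}$.

Every representation in such an $L$ is rigid, by Proposition 3.1 and the finiteness of $H_1(M_n)$. If its projection to $\mathrm{PGL}_2$ is reducible, its centralizer has dimension greater than $r-1$. If the projection is irreducible, then $L$ is of the first or third type, and the centralizer is the connected group $Z(L)$.

By (1), $\mathrm{BPS}_L(M_n)$ therefore lies in degree $0$. Its dimension $\beta(L)$ is the number of conjugacy classes with irreducible projection. The group $W_G(L)$ acts faithfully on the Lie algebra of $Z(L)$. So Molien's formula shows that $L$ contributes $\beta(L)/|W_G(L)|$ to $\kappa(G)$.

The first type contributes equally for the two groups, since the relative Weyl groups agree. The second type has $\beta=0$. The third has $\beta=n(16n+4)^{r-1}$ and $|W_G(L)|=2^{r-1}(r-1)!$. Hence
$$\kappa(\mathrm{SO}_{2r+1})-\kappa(\mathrm{Sp}_{2r})=\frac{n(8n+2)^{r-1}}{(r-1)!}>0 .$$

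This excludes an isomorphism after any even shift. An odd shift is impossible as well. On both sides, the part of the Poincaré series of parity $r$ has a pole of order $r$ at $x=1$, coming from $T$, while the other part has a pole of order at most $r-1$. ∎

## 4. Proof of Theorem B

Fix $n\ge2$. The twist knot with $2n+1$ crossings has group
$$\Gamma=\langle a,b\mid w^na=bw^n\rangle,\qquad w=ba^{-1}b^{-1}a .$$
Its meridian is $a$ and its longitude is $\lambda=\bar w^nw^n$, where $\bar w=ab^{-1}a^{-1}b$. For this standard description, and for Riley's matrix method used below, see [HS].

Let $N_n$ be the Dehn filling that kills $\lambda a^{-(4n+2)}$. Nontrivial exceptional surgeries on a hyperbolic twist knot have integer slopes of absolute value at most $4$ [BW]. So $N_n$ is hyperbolic, by geometrization.

The Alexander polynomial of the knot is $n\tau^2-(2n-1)\tau+n$. Its roots satisfy $\tau+\tau^{-1}=2-1/n$, so they are not roots of unity. Thus $H^1(\Gamma,\mathbb C_\psi)=0$ for every nontrivial character $\psi$ of finite order. Since $H_1(N_n)$ is finite, Lemma 2.1(a) applies to $\pi_1N_n$. By (1), reducible representations contribute neither to $H^0$ nor to BPS cohomology.

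### Step 1. The knot group

Define polynomials $T_j$ and $S_j$ by
$$T_j(\tau+\tau^{-1})=\tau^j+\tau^{-j},\qquad S_j(\tau+\tau^{-1})=\frac{\tau^{j+1}-\tau^{-j-1}}{\tau-\tau^{-1}} .$$
Put $\tau=m^2$ and $\xi=\tau+\tau^{-1}$. Send $a,b$ to
$$A=\begin{pmatrix}m&1\\0&m^{-1}\end{pmatrix},\qquad B=\begin{pmatrix}m&0\\1-y&m^{-1}\end{pmatrix}.$$

An irreducible pair in $\mathrm{SL}_2$ with equal traces is determined up to conjugacy by
$$(\operatorname{tr}A,\operatorname{tr}AB^{-1})=(m+m^{-1},\,y+1).$$
Such pairs form a principal $\mathrm{PGL}_2$-bundle over an open subset of this plane. So every such pair is conjugate to one of the above form, and $(m,y)$ is an étale chart on the stack of these pairs wherever $\tau\ne1$.

Let $W,\bar W$ be the images of $w,\bar w$. Multiplication gives
$$W=\begin{pmatrix}1-(y-1)\tau& m^{-1}-my\\ (y-1)(my-m^{-1})& y^2-(y-1)\tau^{-1}\end{pmatrix},\qquad \bar W_{21}=(y-1)(ym^{-1}-m),$$
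$$z:=\operatorname{tr}W=\operatorname{tr}\bar W=\xi+1-y(\xi-y).$$
Using $W^n=S_{n-1}(z)W-S_{n-2}(z)I$, we obtain
$$W^nA-BW^n=\Phi\begin{pmatrix}0&1\\y-1&0\end{pmatrix},\qquad \Phi=(\xi-y)S_{n-1}(z)-S_{n-2}(z).$$

The polynomial $-\Phi$ is monic of degree $2n-1$ in $y$. So $\mathcal O=\mathbb C[m^{\pm1},y]/(\Phi)$ is free over $\mathbb C[m^{\pm1}]$. In $\mathcal O$:

- $S_{n-1}(z)$ is a unit, because $S_{n-1}$ and $S_{n-2}$ are coprime;
- $y-\tau$ is a unit, because $\Phi|_{y=\tau}=\tau^{-n}$;
- $y-1$ is not a zero divisor, because $\Phi|_{y=1}=n\xi-2n+1\ne0$.

The matrix $\Lambda=\bar W^nW^n$ commutes with $A$ over $\mathcal O$, so it is upper triangular. Comparing the $(2,1)$ entries in $W^n=\bar W^{-n}\Lambda$ gives
$$\Lambda_{11}=\frac{1-\tau y}{y-\tau}.$$

### Step 2. The two values of the obstruction

Write
$$\Lambda A^{-(4n+2)}=\begin{pmatrix}f&g\\0&f^{-1}\end{pmatrix}.$$
Then $f=\tau^{-2n-1}\Lambda_{11}$. Commutation with $A$ gives $(m-m^{-1})g=f-f^{-1}$. Let $Z_\pm\subset\operatorname{Spec}\mathcal O$ be the closed subscheme where this matrix equals $\pm I$. Put
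$$D_+=yT_n(\xi)-T_{n+1}(\xi),\qquad D_-=yS_{n-1}(\xi)-S_n(\xi).$$
Write $\sim$ for equality up to a unit of $\mathcal O$. The formula for $\Lambda_{11}$ gives
$$f-1\sim D_+,\qquad f+1\sim(\tau-1)(\tau+1)D_-,\qquad g\sim(\tau+1)D_+D_- .$$
The ideal $(\tau-1,D_+)$ contains both $f-1$ and $f+1$, so it is the unit ideal. Hence, as schemes,
$$Z_+=\{\Phi=D_+=0\},\qquad Z_-=\{\Phi=(\tau+1)D_-=0\}. \tag{4}$$

### Step 3. Elimination

In this step, $T_j$ and $S_j$ without an argument are evaluated at $\xi$.

On $D_+=0$ the function $T_n$ is invertible, and
$$y=T_{n+1}/T_n,\qquad \xi-y=T_{n-1}/T_n,\qquad z=\xi+(4-\xi^2)/T_n^2 .$$
The equation $\Phi=0$ becomes the vanishing of the polynomial
$$F_+(\xi)=T_n^{2n-2}\bigl[T_{n-1}S_{n-1}(z)-T_nS_{n-2}(z)\bigr].$$
Modulo $T_n$ this is $T_{n-1}(4-\xi^2)^{n-1}$, so $F_+$ is coprime to $T_n$.

The bracket has total degree at most $2n-2$ in $(\xi,z)$, and it equals $2$ when $z=\xi$. In particular $F_+(\pm2)\ne0$. As $\xi\to\infty$ we have $z-\xi=O(\xi^{2-2n})$, so the bracket is $2+O(\xi^{-1})$. Thus
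$$\deg F_+=2n(n-1).$$

On $D_-=0$ the function $S_{n-1}$ is invertible, and
$$y=S_n/S_{n-1},\qquad \xi-y=S_{n-2}/S_{n-1},\qquad z=\xi+1/S_{n-1}^2 .$$
The equation $\Phi=0$ becomes the vanishing of
$$F_-(\xi)=S_{n-1}^{2n-2}\bigl[S_{n-2}\,S_{n-1}(z)-S_{n-1}\,S_{n-2}(z)\bigr]\in\mathbb Z[\xi].$$
We have $F_-\equiv S_{n-2}$ modulo $S_{n-1}$ in $\mathbb Z[\xi]$. At $\xi=\pm2$ we have $|S_{n-1}|=n$ and $|S_{n-2}|=n-1$. Since $n\ge2$, it follows that $F_-(\pm2)\neq0$.

This bracket has total degree at most $2n-3$ and vanishes when $z=\xi$. Again $z-\xi=O(\xi^{2-2n})$, so the bracket is $O(\xi^{-2})$ at infinity. Thus
$$\deg F_-\le 2(n-1)^2-2=2n(n-2).$$

By (4), $Z_+$ is the subscheme $F_+(\xi)=0$ of the punctured $m$-line. The scheme $Z_-$ is the disjoint union of the subscheme $F_-(\xi)=0$ and the scheme $\{m=\pm i,\ \Phi|_{\xi=-2}=0\}$.

No point of $Z_\pm$ has $\tau=1$. So $A$ and $B$ do not commute at these points. The corresponding representations are irreducible, since reducible representations of $\pi_1N_n$ in $\mathrm{PGL}_2$ are diagonalizable.

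### Step 4. Counting

The map from the $\mathrm{SL}_2$-representation stack of $\Gamma$ to the $\mathrm{PGL}_2$-representation stack is étale and surjective. Hence $Z_+$ is an étale cover of the irreducible locus of $\mathrm{Loc}_{\mathrm{SL}_2}(N_n)$. Likewise $Z_+\sqcup Z_-$ is an étale cover of the irreducible locus of $\mathrm{Loc}_{\mathrm{PGL}_2}(N_n)$.

The map $m\mapsto\xi$ is étale where $\xi\ne\pm2$. By (V2), the stalk dimensions of $\varphi$ are therefore the root multiplicities of $F_+$, $F_-$ and $\Phi|_{\xi=-2}$.

Conjugacy classes in $\mathrm{SL}_2$ are distinguished by $(m+m^{-1},y)$. Each root of $F_+$ gives two of them. By (V3),
$$\dim H^0_{\mathrm{SL}_2}(N_n)=2\deg F_+=4n(n-1).$$

Conjugacy classes in $\mathrm{PGL}_2$ are determined by $(\xi,y)$. Each contributes the invariants of its stalk under a finite group. Therefore
$$\dim H^0_{\mathrm{PGL}_2}(N_n)\le\deg F_++\deg F_-+(2n-1)\le4n(n-1)-1 .$$
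Both good moduli spaces are finite, so BPS cohomology equals $H^0$. ∎

For example, for the knot $5_2$ we have $n=2$, $F_+=2\xi^4-\xi^3-8\xi^2+4\xi+8$ and $F_-=1$. The two dimensions are $8$ and at most $7$.

## 5. Proof of Theorem C

Let $E,E'$ be two copies of the same oriented trefoil exterior. They have peripheral bases $(\mu,h)$ and $(\mu',h')$, and longitudes $\lambda=h-6\mu$ and $\lambda'=h'-6\mu'$, written additively. Define $Y_l=E\cup E'$ by the orientation-reversing gluing
$$h'=\mu,\qquad \mu'=h-l\mu .$$
The manifold $Y_0$ is one of Motegi's examples [Mo].

We have $\lambda'=(6l+1)\mu-6h$. The intersection numbers are therefore
$$|\lambda\cdot\lambda'|=d_l,\qquad|\lambda\cdot h'|=1,\qquad|h\cdot\lambda'|=6l+1,\qquad|h\cdot h'|=1 . \tag{5}$$
All four are odd, and $H_1(Y_l)=\mathbb Z/d_l$.

### 5.1. Representations

**Proposition 5.1.** There are exactly $c_l$ conjugacy classes of representations $\pi_1Y_l\to\mathrm{SL}_2$, and all are rigid.

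*Proof.* Suppose $\rho$ is nonabelian on $E'$. By (2), $\rho(\mu)=\rho(h')$ is central. Then $\rho(\pi_1E)$ is central, and hence so is $\rho(\mu')$. This is a contradiction. So every $\rho$ is abelian on $E'$, and the representations are those of $\pi_1E/\langle\!\langle\mu^{6l+1}h^{-6}\rangle\!\rangle$.

The abelian ones form $(d_l+1)/2$ classes. For a nonabelian one, $\rho(u)$ and $\rho(v)$ are noncentral. So (2) forces $\rho(h)=-I$, $\operatorname{tr}\rho(u)=0$ and $\operatorname{tr}\rho(v)=1$. The remaining relation says that
$$x:=\operatorname{tr}\rho(uv^{-1})=\zeta+\zeta^{-1},\qquad \zeta^{6l+1}=1,\ \zeta\ne1 .$$
Since $\zeta$ has odd order, $\operatorname{tr}\rho([u,v])=x^2-1\ne2$. Each of the $3l$ values of $x$ therefore gives exactly one class, which is irreducible.

For rigidity, note that $\mathrm{Ad}\,\rho(\mu')$ has odd order in every case. So $\mathfrak{sl}_2$ restricts on $\pi_1E'$ to a sum of characters $\psi$ of odd order. Cocycles in $\mathbb C_\psi$ are the solutions of the nontrivial equation
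$$(1+\psi(u'))\,z(u')=(1+\psi(v')+\psi(v')^2)\,z(v').$$
They form a line, so they are all inflated from the abelianization $\mathbb Z$.

If $\rho$ is abelian, the same argument applies to $E$. Every cocycle then factors through the finite group $H_1(Y_l)$, and is a coboundary.

If $\rho$ is irreducible, Lemma 2.1(b) shows that every cocycle factors through
$$\langle u,v,\mu\mid u^2=v^3=\mu^{6l+1}=1,\ u=\mu v\rangle .$$
For $g=u,v,\mu$, the value $z(g)$ lies in the plane $(1-g)\mathfrak{sl}_2$. The planes for $u$ and $\mu$ are distinct. So the relation $z(u)=z(\mu)+\mu z(v)$ imposes three independent conditions. Hence $\dim Z^1\le3=\dim B^1$. ∎

The representation scheme is thus a smooth disjoint union of $c_l$ orbits. Each orbit is homotopy equivalent to a point, $S^2$ or $\mathbb{RP}^3$, and has complex dimension $0$, $2$ or $3$ respectively. By (V1), each contributes at most one dimension to $HP^0_\sharp$. Hence $\dim HP^0_\sharp(Y_l)\le c_l$.

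### 5.2. Gluing skein modules along a torus

Let $\Sigma=\partial E'$, and let $\mathcal B$ be its skein algebra over $\mathbb C(t)$. Morita statements like the next lemma appear in [GJV]. We give a direct proof.

**Lemma 5.2.** $\mathrm{Sk}(Y_l)\cong\mathrm{Sk}(E)\otimes_{\mathcal B}\mathrm{Sk}(E')$.

*Proof.* Walker's gluing theorem [GJS, §2] presents $\mathrm{Sk}(Y_l)$ as a quotient of $\bigoplus_c\mathrm{Sk}(E;c)\otimes\mathrm{Sk}(E';c)$. Here $c$ runs over finite sets of framed points of $\Sigma$. The relations are $\eta f\otimes\eta'=\eta\otimes f\eta'$, for morphisms $f$ of the skein category of $\Sigma$. Only even $|c|$ contribute.

It suffices to write $\mathrm{id}_c=\sum f_ig_i$ for each such $c$, with $g_i:c\to\emptyset$ and $f_i:\emptyset\to c$. Indeed, $\eta\otimes\eta'\mapsto\sum\eta f_i\otimes g_i\eta'$ is then inverse to the natural map.

Let $k=|c|\ge2$. Let $Q$ be the quotient of $\mathrm{End}(c)$ by the ideal spanned by morphisms factoring through $k-2$ points. By induction, it suffices to show that $Q=0$.

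Place the points close together on the diagonal of $\Sigma=\mathbb R^2/\mathbb Z^2$. Frame all braids by a constant vector field normal to the diagonal. The braid group of $\Sigma$ then maps to the units of $Q$. By the Kauffman relation, the elementary half twists $\sigma_i$ map to the scalar $t^{\pm1}$.

Let $x_j$ and $y_j$ be the braids moving the $j$-th point around its horizontal and vertical circle. They satisfy three standard relations.

- Each $x_j$ is obtained from $x_2$ by multiplying on both sides by words in the $\sigma_i$.
- The product $x_1\cdots x_k$ is central, because it comes from a loop of translations of $\Sigma$.
- The commutator $[x_2,y_1]$ is conjugate to $\sigma_1^{\pm2}$, because the two paths cross exactly once.

In $Q$, the first two relations show that $x_2^k$ commutes with $y_1$. The third gives $[x_2^k,y_1]=t^{\pm2k}$. Since $t^{2k}-1$ is invertible, $Q=0$. ∎

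### 5.3. The quantum torus computation

Let $\mathcal A$ be the $\mathbb C(t)$-algebra with basis $e_\alpha$, for $\alpha\in H=H_1(\Sigma)$, and product $e_\alpha e_\beta=t^{\alpha\cdot\beta}e_{\alpha+\beta}$. Let $s$ be the involution $e_\alpha\mapsto e_{-\alpha}$. Put $\tilde{\mathcal A}=\mathcal A\rtimes\langle s\rangle$ and $\mathbf e=(1+s)/2$. Frohman and Gelca [FG] identify $\mathcal B$ with $\mathcal A^s\cong\mathbf e\tilde{\mathcal A}\mathbf e$.

Modulo the ideal generated by $\mathbf e$ we have $s=-1$, and hence $e_\alpha=e_{-\alpha}$. Since $\mathcal A$ is simple, this quotient is zero. So $\mathbf e$ is a full idempotent. For a right $\tilde{\mathcal A}$-module $P$ and a left $\tilde{\mathcal A}$-module $P'$, Morita theory gives
$$P\mathbf e\otimes_{\mathcal B}\mathbf eP'\cong P\otimes_{\tilde{\mathcal A}}P'\cong(P\otimes_{\mathcal A}P')^s . \tag{6}$$

For primitive $\alpha$ and a sign $\epsilon$, let
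$$V^\epsilon_\alpha=\mathcal A/\mathcal A(e_\alpha-\epsilon),$$
with $s$ acting on the class of $1$ by $\epsilon$. Let $U^\epsilon_\alpha=\mathcal A/(e_\alpha-\epsilon)\mathcal A$ be the analogous right module.

We use Gelca's computation of the skein module of the trefoil exterior [Ge], in the form given by Berest and Samuelson [BS, §4]. It states that $\mathrm{Sk}(E')\cong\mathbf eP'$ for an $\tilde{\mathcal A}$-module $P'$ with an exact sequence
$$0\to V^-_{\lambda'}\to P'\to V^+_{h'}\to0 . \tag{7}$$
The submodule is their sign representation. The quotient is their polynomial representation, twisted to the fibre slope. Statement (7) is unchanged by $t\mapsto t^{-1}$, so it holds for either handedness of the trefoil.

Reversing the orientation of $\Sigma$ replaces $\mathcal A$ by its opposite algebra. So likewise $\mathrm{Sk}(E)\cong P\mathbf e$, with
$$0\to U^-_\lambda\to P\to U^+_h\to0 . \tag{8}$$

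**Lemma 5.3.** If $d=|\alpha\cdot\beta|$ is odd, then $\mathrm{Tor}^{\mathcal A}_1(U^\epsilon_\alpha,V^{\epsilon'}_\beta)=0$ and
$$\dim\,(U^\epsilon_\alpha\otimes_{\mathcal A}V^{\epsilon'}_\beta)^s=\frac{d+\epsilon\epsilon'}2 .$$

*Proof.* The Tor group and the tensor product are the kernel and cokernel of $e_\alpha-\epsilon$ on $V^{\epsilon'}_\beta$. This module has a basis indexed by $H/\mathbb Z\beta\cong\mathbb Z$, and $e_\alpha$ shifts the index by $\pm d$ with nonzero coefficients. So the kernel vanishes. The cokernel is a sum of $d$ lines indexed by $H/\langle\alpha,\beta\rangle$.

The involution $s$ sends the line of $\gamma$ to the line of $-\gamma$. Since $d$ is odd, it preserves only the line of $0$, on which it acts by $\epsilon\epsilon'$. ∎

By the vanishing of Tor, (7) and (8) give an $s$-stable filtration of $P\otimes_{\mathcal A}P'$ whose subquotients are the four products $U\otimes_{\mathcal A} V$. Lemma 5.2, (5), (6) and Lemma 5.3 now give
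$$\dim\mathrm{Sk}(Y_l)=\underbrace{\frac{d_l+1}2}_{(\lambda,\lambda')}+\underbrace{\frac{1-1}2}_{(\lambda,h')}+\underbrace{\frac{(6l+1)-1}2}_{(h,\lambda')}+\underbrace{\frac{1+1}2}_{(h,h')}=c_l+1 .$$
This proves Theorem C. ∎

The first three terms match the representations in Proposition 5.1. The last term corresponds to no representation of $\pi_1Y_l$.

As a check on the signs, a solid torus with meridian $\beta$ has skein module $\mathbf eV_\beta^-$. The same computation gives dimensions $1$, $3$ and $4$ for the trefoil fillings $S^3$, $\Sigma(2,3,5)$ and $\Sigma(2,3,7)$. These are their numbers of characters, in agreement with [DKS].
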